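\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bof}{\mathbb F}
\newcommand{\co}{\mathcal O}
\newcommand{\ct}{\mathcal T}
\newcommand{\cg}{\mathcal G}
\newcommand{\cm}{\mathcal M}
\newcommand{\cp}{\mathcal P}
\newcommand{\cb}{\mathcal B}
\newcommand{\ft}{\mathfrak t}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\title[On the Bloch-Kato lattice for Tate motives]{On the Bloch-Kato lattice for Tate motives over arbitrary $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

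\begin{document}

\begin{abstract}
For a finite extension $K/\bq_p$ and $r\geq 2$ the Bloch-Kato logarithm carries $H^1(K,\bz_p(r))$ to a lattice in $K$, whose volume is the subject of the local Tamagawa number conjecture. We determine the lattice itself, for all $K$, $p$ and $r$, in terms of values of polylogarithms. For odd $p$ we write down a basis and show that, up to an error $O(\log r)$, the elementary divisors are given by the ramification breaks of $K$. The equivariant conjecture for all $r\geq2$ and all Galois extensions of degree prime to $p$ is a corollary.
\end{abstract}

\maketitle

\section{Introduction}

Let $K/\bq_p$ be a finite extension and $r\geq 2$. The exponential map $\exp:K\to H^1(K,\bq_p(r))$ of Bloch and Kato \cite{bk} is an isomorphism, so that
\[ L_r:=\exp^{-1}\bigl(\im H^1(K,\bz_p(r))\bigr)\subset K \]
is a $\bz_p$-lattice. The local Tamagawa number conjecture of Fontaine and Perrin-Riou \cite{fpr} and Kato \cite{kato} predicts its volume, and the equivariant conjecture of Fukaya and Kato \cite{fk} refines the volume to a class in a relative $K$-group. As Daigle and Flach point out \cite[\S2]{df}, either statement says much less than where $L_r$ lies with respect to $\co_K$. The purpose of this paper is to determine $L_r$.

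The conjecture for $\bq_p(r)$ was proven for unramified $K$ in \cite{bk}, and for cyclotomic $K$ by means of Iwasawa theory \cite{pr}, \cite{kato}, \cite{bb}, \cite{venj}. The main theorem of \cite{df} is the equivariant conjecture for $r=2$ and $K/\bq_p$ Galois of degree prime to $p$ with ramification index less than $p/4$. Flach, Krause and Morin \cite{fkm} have announced the non-equivariant conjecture for all $K$. As for the group $H^1(K,\bz_p(r))$ itself, the syntomic complex of Fontaine and Messing computes it for $r\leq p-2$ \cite{fm}, \cite{kur}, and in general up to an error exponential in $r$ \cite{cn}. Prismatic descent gives a calculation modulo $p$ \cite{lw} and an algorithm for the syntomic cohomology of the quotients of $\co_K$ \cite{akn}.

To state our results, let $F\subseteq K$ be the maximal unramified subfield, $e=[K:F]$ and $f=[F:\bq_p]$. Fix a uniformizer $\varpi$ of $K$ and roots of unity $\omega_1,\dots,\omega_f$ of order prime to $p$ which form a $\bz_p$-basis of $\co_F$. We normalize $v_p(p)=1$ and put $\Li_r(u)=\sum_{n\geq1}u^n/n^r$ and
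\[ N_r=\frac{pr}{p-1},\qquad I_r=\{m\in\bz\mid 0<m<eN_r,\ p\nmid m\}.\]
Let $I_r^+$ be $I_r\cup\{eN_r\}$ if $eN_r$ is an integer, and $I_r$ otherwise. By a \emph{ladder} we mean a power series
\[ P(u)=\sum_{m\in I_r^+}\sum_{i=1}^f c_{m,i}\Li_r(\omega_iu^m),\qquad c_{m,i}\in\bq_p, \]
with $P'(\varpi)=\cdots=P^{(r-1)}(\varpi)=0$, or equivalently with
\[ \sum_{m,i}c_{m,i}\,m^j\Li_{r-j}(\omega_i\varpi^m)=0\qquad\text{for }1\leq j\leq r-1.\]

Section \ref{sec:series} contains some estimates for such series, and in section \ref{sec:rec} we construct a cocycle representing $\exp(P(\varpi))$. In section \ref{sec:main} we prove our main result, in which $K$, $p$ and $\varpi$ are arbitrary.

\begin{theorem}\label{main}
For $r\geq2$ the lattice $L_r$ is the set of values $P(\varpi)$ of those ladders $P$ which have coefficients $c_{m,i}\in\bz_p$ and satisfy $v_p(zP'(z))\geq N_{r-1}$ for all $z\in\bar\bq_p$ with $v_p(z)\geq 1/e$.
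\end{theorem}

For odd $p$ a suitable choice of $\varpi$ makes both the inequality and the index $m=eN_r$ superfluous. Let $K^c$ be the first layer of the cyclotomic $\bz_p$-extension of $K$. Since the uniformizers generate $K^\times$, one of them is not a norm from $K^c$.

\begin{theorem}\label{basis}
Assume that $p$ is odd and that $\varpi$ is not a norm from $K^c$, and let $r\geq2$. For each $m\in I_r\setminus I_{r-1}$ and $1\leq i\leq f$ there is a unique ladder of the form
\[ P_{m,i}=\Li_r(\omega_iu^m)+\sum_{m'\in I_{r-1}}\sum_{i'=1}^fc_{m',i'}\Li_r(\omega_{i'}u^{m'}).\]
The $c_{m',i'}$ lie in $p\bz_p$, and the values $P_{m,i}(\varpi)$ form a $\bz_p$-basis of $L_r$.
\end{theorem}

In section \ref{sec:vol} we take the determinant of this basis. For odd $p$ this gives another proof of the non-equivariant conjecture (Prop. \ref{index}), and it removes the restrictions on $r$ and $e$ from the theorem of Daigle and Flach.

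\begin{corollary}\label{tnc}
Let $p$ be odd and $K/\bq_p$ Galois of degree prime to $p$. Then the equivariant local Tamagawa number conjecture for $\bq_p(r)$ is true for every $r\geq2$.
\end{corollary}

Finally, in section \ref{sec:pos} we compare $L_r$ with $\co_K$. Let $K^{(\nu)}$ be the largest subfield of $K$ whose ramification breaks in the upper numbering are at most $\nu$, so that $K^{(0)}$ is the maximal tamely ramified subfield. Put $\nu_0=0$, let $\nu_1<\dots<\nu_l$ be the positive jumps of this filtration, and set
\[ M_r=\sum_{i=0}^l\Bigl\{c\in K^{(\nu_i)}\ \Big|\ v_p(c)>r\Bigl(\nu_i+\frac p{p-1}\Bigr)-1\Bigr\}.\]

\begin{theorem}\label{position}
One has $M_r\subseteq L_r$ for all $r\geq2$. If $p$ is odd then
\[ [L_r:M_r]\leq C\cdot r^{[K:\bq_p]} \]
with $C$ depending only on $K$, and the exponent cannot be lowered. In particular, the elementary divisors of $L_r$ with respect to $\co_K$ have valuations
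\[ r\Bigl(\nu_i+\frac p{p-1}\Bigr)+O(\log r) \]
with multiplicities $[K^{(\nu_i)}:\bq_p]-[K^{(\nu_{i-1})}:\bq_p]$, where the second term is $0$ for $i=0$.
\end{theorem}

We know of no earlier description of $L_r$ valid for all $K$ and $r$. Our model was the case $r=1$, where $I_1^+$ indexes the classical generators of the principal units \cite[Ch. I, \S6]{fv} (see \cite{hc} for Lubin-Tate groups). The shape of a ladder is suggested by Zagier's conjecture \cite{zagier} and its $p$-adic counterpart \cite{bdj}. Two things are left undone here. We obtain a closed formula for the elementary divisors only under a condition on $e$ and $r$ (Prop. \ref{closed}); otherwise they have to be computed from Theorem \ref{basis}. We also do not deduce the equivariant conjecture when $p$ divides the degree.

\section{Power series}\label{sec:series}

Let $k$ be the residue field of $K$, $q=p^f$, $\sigma$ the Frobenius of $F$ and $\chi$ the cyclotomic character. A bar denotes reduction modulo $p$. We put
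\[ \rho_r=\frac r{p-1},\qquad w_r=|H^0(K,\bq_p/\bz_p(r))|.\]
From now on we allow $r=1$ unless $L_r$ is mentioned, and we abbreviate $\rho=\rho_r$ and $N=N_r$. Note that $N=p\rho=r+\rho=N_{r-1}+N_1$ and $1<N_1\leq2$. If $eN$ is an integer then it is divisible by $p$. The set
\[ J_r=\{n\in\bz\mid e\rho<n\leq eN\} \]
consists of $er$ consecutive integers, the least of which we call $n_r$. Taking the prime-to-$p$ part is a bijection $J_r\to I_r$.

Let $E=p+\dots+\epsilon u^e\in\co_F[u]$ be the Eisenstein polynomial of $\varpi$, scaled to have constant term $p$. Since $\bq_p(\mu_p)=\bq_p(\sqrt[p-1]{-p})$, we have $w_r>1$ if and only if $(-p)^r$ is a $(p-1)$-th power in $K$. As $-p\equiv\epsilon\varpi^e \bmod\varpi^{e+1}$, this holds if and only if $e\rho\in\bz$ and the map
\begin{equation}\label{AS} k\to k,\qquad a\mapsto\bar\epsilon^{\,r}a-a^p\end{equation}
is not bijective. In this case the cokernel of (\ref{AS}) has order $p$ and we fix $\xi\in\co_F$ lifting a generator. If $w_r=1$ we put $\xi=0$.

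\subsection{The ring $\ct$}
Let $\ct\subset F[[u]]$ be the ring of series converging on the disc $v_p(u)\geq1/e$, with its Gauss valuation
\[ v\Bigl(\sum a_nu^n\Bigr)=\min_n\bigl(v_p(a_n)+n/e\bigr).\]
An exponent $n$ at which the minimum is attained is called \emph{dominant}. The least and the greatest dominant exponent are both additive in products. For $E$ they are $0$ and $e$, and $v(E)=1$. The ring $\ct$ carries the operators $\varphi(\sum a_nu^n)=\sum\sigma(a_n)u^{pn}$ and $\partial=u\frac d{du}$, and we have
\begin{equation}\label{step} v\bigl(p^{-r}\varphi(au^n)\bigr)=v(au^n)+(p-1)(n/e-\rho_r).\end{equation}
Taylor expansion at $\varpi$ identifies $R_r:=\ct/E^r$ with $K[u]/(u-\varpi)^r$. So the vanishing conditions in the definition of a ladder say that $E^{r-1}\mid\partial P$, and $K$ is the kernel of $\partial:R_r\to R_{r-1}$. The inequality in Theorem \ref{main} says that $v(\partial P)\geq N_{r-1}$.

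\begin{lemma}\label{division}
Let $W$ be the $F$-span of the $u^n$ with $n\in J_r$.
\begin{itemize}
\item[a)] Each $h\in u^{n_r}\ct$ equals $E^rx+y$ with $x\in u^{n_r}\ct$, $y\in W$ and $v(E^rx),v(y)\geq v(h)$.
\item[b)] The map $W\to R_r$ is an isometric isomorphism for the quotient valuation on $R_r$, which we again denote by $v$.
\end{itemize}
\end{lemma}

\begin{proof}
Part a) is Weierstrass division of $u^{-n_r}h$ by $E^r$. The map in b) is injective for degree reasons. The polynomial $(1-(E/p)^r)^{n_r}$ has valuation $\geq0$, is divisible by $u^{n_r}$ and is congruent to $1$ modulo $E^r$. Multiplying by it and applying a), we replace any $h\in\ct$ by a congruent $y\in W$ with $v(y)\geq v(h)$.
\end{proof}

\subsection{Polylogarithms}
For $g\in u\ct$ the series
\[ \ell_r(g)=\sum_{i\geq0}p^{-ri}\varphi^i(g)\]
converges to the unique $P\in u\ct$ with $(1-p^{-r}\varphi)P=g$, and $\partial\ell_r(g)=\ell_{r-1}(\partial g)$. For example,
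\begin{equation}\label{gmi} \Li_r(\omega_iu^m)=\ell_r(g_{m,i}),\qquad g_{m,i}:=\sum_{p\nmid n}n^{-r}\omega_i^nu^{mn}.\end{equation}

\begin{definition}
A series $g\in u\co_F[[u]]$ is \emph{admissible} if every exponent occurring in it is prime to $p$ or at least $eN$. It is \emph{reduced} if moreover the coefficient of $u^{eN}$ (taken to be $0$ if $eN\notin\bz$) lies in $\bz_p\xi$. We write $m(g)\leq\infty$ for the order of $\bar g\in k[[u]]$.
\end{definition}

\begin{lemma}\label{dominant}
Let $g$ be admissible and $P=\ell_r(g)$, and assume $E^{r-1}\mid\partial P$.
\begin{itemize}
\item[a)] $v(g)\geq\min\{v(\partial P),N\}$.
\item[b)] If $v(\partial P)<N_{r-1}$, or if $v(\partial P)<\min\{N_{r-1}+1,m(g)/e\}$, then $r\geq2$ and $v(\partial P)\in N_{r-1}+\bz$.
\end{itemize}
\end{lemma}

\begin{proof}
For $p\nmid m$ the coefficient of $u^m$ in $\partial P$ is $m$ times that in $g$, which gives a). For b) write $g=g'+g''$ where $g'$ is the part of degree $<eN_{r-1}$. Either hypothesis implies $v(\partial P)<v(g'')$, and $v(g'')\leq v(\ell_{r-1}(\partial g''))$ by (\ref{step}). Hence $g'\neq0$, so that $r\geq2$, and $\partial P$ has the same dominant exponents as $\ell_{r-1}(\partial g')$.

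The exponents $m$ of $g'$ are prime to $p$, so the sequences $m,pm,p^2m,\dots$ are disjoint. By (\ref{step}) the valuation along such a sequence drops after an exponent $<e\rho_{r-1}$ and rises after an exponent $>e\rho_{r-1}$. All dominant exponents therefore lie in the interval $[e\rho_{r-1},eN_{r-1}]$, which has length $e(r-1)$. Since $E^{r-1}\mid\partial P$, both endpoints must be dominant.
\end{proof}

\section{The reciprocity law}\label{sec:rec}

\subsection{Periods}
Let $\co^\flat$ be the tilt of $\co_{\mathbb C_p}$, with valuation $v^\flat$, and put $A=W(\co^\flat)$. The formula $v(\sum p^i[x_i])=\min_i(i+v^\flat(x_i))$ defines a $G_K$-invariant valuation on $A[1/p]$, and the completion is the ring $B=B^+_{\max}\subset B_{dR}^+$ (\cite[Ch. 1]{ff}, \cite[\S III.2]{colmez}). It is clear from the formula that
\begin{equation}\label{phiv} v(\varphi Z)\leq p\,v(Z)\qquad\text{for }Z\in A.\end{equation}
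Let $\zeta\in\co^\flat$ be a compatible system of primitive $p$-power roots of unity, $\mu=[\zeta]-1$ and $t=\log[\zeta]$. There is an exact sequence \cite[\S III.3]{colmez}
\begin{equation}\label{fund} 0\to\bq_pt^r\to B^{\varphi=p^r}\to B_{dR}^+/t^r\to0\end{equation}
whose connecting homomorphism on $K$ is $\exp$ (the sign will not matter).

Choose a compatible system $\varpi^\flat=(\varpi^{1/p^n})_n$. Then $u\mapsto[\varpi^\flat]$ defines an isometric, $\varphi$-equivariant embedding $\ct\subset B$, under which $\co_F[[u]]\subset A$ and $u\equiv\varpi\bmod tB_{dR}^+$. Both $E$ and $\mu/\varphi^{-1}(\mu)$ generate the kernel of $A\to\co_{\mathbb C_p}$, so they differ by a unit. Hence $v(\mu)\geq1+v(\mu)/p$ by (\ref{phiv}), whereas $v(\mu)\leq v^\flat(\zeta-1)=N_1$. It follows that
\[ v(\mu)=v(t)=N_1,\qquad v(\varphi^{-1}\mu)=\rho_1,\qquad v(t^r)=N.\]

Define the Kummer cocycle $\alpha:G_K\to\bz_p$ by $\tau(u)=[\zeta]^{\alpha(\tau)}u$. As $\varpi\notin(K^\times)^p$, some $\alpha(\tau)$ is a unit. For $Z\in\ct$ we have $\tau Z=\sum_j(\alpha(\tau)t)^j\partial^jZ/j!$, and therefore
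\begin{equation}\label{taylor}
\begin{aligned} v\bigl((\tau-1)Z-\alpha(\tau)t\,\partial Z\bigr)&\geq N_1+1+v(\partial Z),\\ v\bigl((\tau-1)Z\bigr)&\geq N_1+v(\partial Z)\geq N_1+v(Z).\end{aligned}
\end{equation}
Let $K_\infty=\bigcup_n K(\varpi^{1/p^n})$ and let $G_\infty$ be its absolute Galois group, which fixes $\ct$. By \cite{wint} the field of norms of $K_\infty/K$ is $k((u))$, and the action on $\co^\flat$ identifies $G_\infty$ with the absolute Galois group of $k((u))$.

The following objects are familiar from Kisin's work \cite{kisin}, and the operator $\Phi$ also underlies the relative syntomic complexes of \cite{lw} and \cite{akn}. Put
\[ \Lambda=\prod_{n\geq1}\varphi^n(E/p),\qquad\lambda=(E\Lambda)^r,\qquad\Phi=E^r-\varphi.\]
We have $v(\Lambda-1)>0$, so $\Lambda\in\ct^\times$ and $v(\lambda)=r$. Since $\varphi(E\Lambda)=p\Lambda$,
\begin{equation}\label{conj}(1-p^{-r}\varphi)(\lambda Z)=\Lambda^r\Phi(Z)\qquad\text{for }Z\in B.\end{equation}

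\begin{lemma}\label{Phi}
\begin{itemize}
\item[a)] The map $\Phi:A\to A$ is surjective. Its kernel is $\bz_p\ft$ for an element $\ft$ with $\lambda\ft=t^r$.
\item[b)] $v(Z)\geq\min\{\rho,v(\Phi Z)/p\}$ for all $Z\in A$.
\item[c)] If $Z\in A$ and $\Phi Z\in\co_F[[u]]$, then for all $\tau\in G_K$
\[ v\bigl((\tau-1)(\lambda Z)\bigr)\geq r+\min\{\rho,(N_1+v(\Phi Z))/p\}.\]
\end{itemize}
\end{lemma}

\begin{proof}
Modulo $p$ the map $\Phi$ is $X\mapsto\bar\epsilon^{\,r}u^{er}X-X^p$, which is surjective on $\co^\flat$ with kernel of order $p$. So $\Phi$ is surjective and its kernel is free of rank one, generated by any of its elements which is nonzero modulo $p$. Write $E=\eta\mu/\varphi^{-1}(\mu)$ with $\eta\in A^\times$. The same argument gives $z\in A^\times$ with $\varphi z=\eta^rz$, and $\ft=z\varphi^{-1}(\mu)^r$ then generates the kernel. By (\ref{conj}) and (\ref{fund}) we have $\lambda\ft\in\bq_pt^r$. As both $\lambda\ft$ and $t^r$ have valuation $N$, we may rescale $\ft$ by a unit to get a).

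Part b) follows from $p\,v(Z)\geq v(\varphi Z)\geq\min\{r+v(Z),v(\Phi Z)\}$.

For c) note that $\tau(\mu)/\mu$ is a unit of $A$, hence so are $\tau(\ft)/\ft$ and $\tau(\lambda)/\lambda$. Thus $(\tau-1)(\lambda Z)=\lambda Z'$ with $Z'\in A$. By (\ref{conj}) we have $\Lambda^r\Phi Z'=(\tau-1)(\Lambda^r\Phi Z)$, so $v(\Phi Z')\geq N_1+v(\Phi Z)$ by (\ref{taylor}). Now apply b) to $Z'$.
\end{proof}

\subsection{Reduction to polynomials}

\begin{lemma}\label{reduce}
Each $h\in\ct$ is uniquely of the form $\Phi x+y$ with $x\in u^{n_r}\ct$ and $y\in F[u]$ of degree $\leq eN$. One has $v(E^rx),v(y)\geq v(h)$.
\end{lemma}

\begin{proof}
For $x\in u^{n_r}\ct$ we have $v(\varphi x)\geq v(E^rx)+1/e$, because $(p-1)n_r\geq er+1$. If $x\neq0$, then $\Phi x$ therefore has a dominant exponent $\geq n_r+er>eN$, which proves uniqueness. By Lemma \ref{division} a) we can write $h=E^rx_0+y_0=\Phi x_0+y_0+\varphi x_0$ with $x_0$ and $y_0$ as required, and $v(\varphi x_0)\geq v(h)+1/e$. Iterating gives the existence.
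\end{proof}

For $g\in\ct$ we define $x_g$ and $y_g$, which are $\bq_p$-linear in $g$, by applying the lemma to $\Lambda^{-r}g=\Phi x_g+y_g$. A polynomial of degree $\leq eN$ and valuation $>N-1$ has coefficients in $\co_F$, and an element of $\co_F[[u]]$ of order $>eN$ has valuation $>N$. Hence the condition
\begin{equation}\label{int} y_g\in\co_F[u]\quad\text{and}\quad v(E^rx_g)>N-1\end{equation}
holds whenever $\Lambda^{-r}g$ is the sum of an element of $\co_F[[u]]$ and an element of valuation $>N-1$.

\begin{lemma}\label{ybar}
Let $g$ be admissible with $v(g)\geq N_{r-1}$, and put $m=m(g)$.
\begin{itemize}
\item[a)] Condition (\ref{int}) holds.
\item[b)] If $m\leq eN$ and $v(g)\geq\min\{N_{r-1}+1,m/e\}$, then $\bar y_g$ and $\bar g$ have the same term of lowest degree.
\item[c)] If $p$ is odd, then $\bar y_g$ is the part of degree $\leq eN$ of $\bar g\bar U$ for some $\bar U\in1+u^pk[[u^p]]$.
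\end{itemize}
\end{lemma}

\begin{proof}
The only non-integral term of $\varphi^n(E/p)$ is $p^{-1}\sigma^n(\epsilon)u^{ep^n}$, and it has valuation $p^n-1$. Hence
\[ \Lambda^{-r}=U+p^{-1}u^{ep}U'+U''\]
with $U\in1+u^p\co_F[[u^p]]$, $U'\in\co_F[[u]]$ and $v(U'')\geq2(p-1)$.

a) The exponent $eN_{r-1}$ does not occur in $g$, so $g=pg_1+g_2$ with $g_1,g_2\in\co_F[[u]]$ and $v(g_2)>N_{r-1}$. Then $gU+g_1u^{ep}U'$ is integral. Moreover $p^{-1}g_2u^{ep}U'$ has valuation $>N_{r-1}+p-1\geq N-1$, and $gU''$ has valuation $\geq N_{r-1}+2\geq N$.

b) If $m/e\leq N_{r-1}+1$ then $v(g)=m/e$. Otherwise the part of $g$ of degree $<m$ is $pg_1$ where $g_1$ is admissible with $v(g_1)\geq N_{r-1}$, and by a) we can subtract it without changing $\bar y_g$. So we may assume $v(g)=m/e$. Then $\Lambda^{-r}g$ differs from the part of $g$ of degree $\leq m$ by an element of valuation $>m/e$, and by Lemma \ref{reduce} so does $y_g$. The coefficients of such an element in degrees $\leq m$ are divisible by $p$.

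c) For odd $p$ we have $v(\Lambda^{-r}g-gU)\geq N_{r-1}+p-1>N$. So $y_g$ differs from the part of $gU$ of degree $\leq eN$ by a polynomial of degree $\leq eN$ and valuation $>N$, which is divisible by $p$.
\end{proof}

\subsection{The cocycle}
We call $P\in\ct$ \emph{regular} if $E^{r-1}\mid\partial P$ and $v(\partial P)\geq N_{r-1}$, and if $g=(1-p^{-r}\varphi)P$ satisfies $v(g)\geq N_{r-1}$ and (\ref{int}). By Lemmas \ref{dominant} a) and \ref{ybar} a), the first two conditions imply the others if $P=\ell_r(g)$ with $g$ admissible.

Given a regular $P$, choose $X\in A$ with $\Phi X=y_g$ and put
\[ b=P-\lambda(x_g+X).\]
By (\ref{conj}) we have $b\in B^{\varphi=p^r}$, and $b\equiv P\equiv P(\varpi)\bmod t^rB_{dR}^+$. So the cocycle $\kappa$ defined by
\[(\tau-1)b=\kappa(\tau)t^r\]
represents $\exp(P(\varpi))$. Lemma \ref{Phi} b) gives $v(X)\geq\rho_{r-1}$, and therefore
\begin{equation}\label{close} v(b-P)>N-1\qquad\text{if $p$ is odd.}\end{equation}

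\begin{prop}\label{cocycle}
Let $P$ be regular.
\begin{itemize}
\item[a)] The cocycle $\kappa$ has values in $\bz_p$. Its class $\kappa_P\in H^1(K,\bz_p(r))$ is independent of $X$ and linear in $P$, and every cocycle in this class arises from some $X$.
\item[b)] $\tau X=X-\kappa(\tau)\ft$ for $\tau\in G_\infty$. In particular $\bar X\in k[[u]]$ if $\bar\kappa=0$.
\item[c)] If $\bar X\in k[[u]]$ then $v\bigl(\kappa(\tau)t^r-\alpha(\tau)t\,\partial P\bigr)>N$ for all $\tau\in G_K$.
\end{itemize}
\end{prop}

\begin{proof}
a) By (\ref{taylor}) we have $v((\tau-1)P)\geq N$ and $v((\tau-1)(\lambda x_g))>N$. Since $v(y_g)\geq N_{r-1}$, Lemma \ref{Phi} c) gives $v((\tau-1)(\lambda X))\geq N$. As $v(t^r)=N$, we get $\kappa(\tau)\in\bz_p$. Changing $X$ by an element of $\bz_p\ft$ changes $b$ by the corresponding element of $\bz_pt^r$, and the remaining claims follow.

b) The formula holds because $G_\infty$ fixes $\ct$ and $t^r=\lambda\ft$. For the second claim note that $\bar X$ is integral over $k[[u]]$ and separable over $k((u))$.

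c) Lift $\bar X$ to $x_0\in\co_F[[u]]$ of the same order. This order is at least $e\rho_{r-1}$, so $v(\lambda x_0)\geq N_{r-1}+1$ and $v(\Phi x_0)\geq N_{r-1}$. Write $X=x_0+pZ$. Then $\Phi Z=(y_g-\Phi x_0)/p$ lies in $\co_F[[u]]$ and has valuation $\geq N_{r-1}-1$. Lemma \ref{Phi} c) gives
\[ v\bigl((\tau-1)(p\lambda Z)\bigr)\geq1+r+(N-1)/p>N.\]
By (\ref{taylor}) the elements $(\tau-1)(\lambda x_0)$, $(\tau-1)(\lambda x_g)$ and $(\tau-1)P-\alpha(\tau)t\,\partial P$ have valuation $>N$ as well.
\end{proof}

\section{The main result}\label{sec:main}

\subsection{Arbitrary uniformizers}
Let $\bar X\in k[[u]]$ have order $n$. If $n<e\rho$ then $\bar\Phi\bar X$ has order $pn$, and if $n>e\rho$ it has order $>eN$. If $n=e\rho$ then it has order $\geq eN$ and its coefficient of $u^{eN}$ lies in the image of (\ref{AS}). Consequently:
\begin{equation}\label{notimage}
\parbox{0.82\textwidth}{if $g$ is reduced and $m(g)\leq eN$, then no element of $\bar\Phi(k[[u]])$ has the same term of lowest degree as $\bar g$.}
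\end{equation}

\begin{prop}\label{primitive}
Let $g$ be reduced and $P=\ell_r(g)$ regular. If $\kappa_P\in pH^1(K,\bz_p(r))$, then $m(g)>eN$ and $v(\partial P)\geq N_{r-1}+1$.
\end{prop}

\begin{proof}
Choose $X$ such that $\bar\kappa=0$. Then $\bar X\in k[[u]]$, and Prop. \ref{cocycle} c), applied to a $\tau$ for which $\alpha(\tau)$ is a unit, gives $v(\partial P)>N_{r-1}$. By Lemma \ref{dominant} b) and a), both $v(\partial P)$ and $v(g)$ are then at least $\min\{N_{r-1}+1,m(g)/e\}$. If $m(g)\leq eN$, Lemma \ref{ybar} b) applies to $\bar y_g=\bar\Phi\bar X$ and contradicts (\ref{notimage}). So $m(g)>eN$, and the bound for $v(\partial P)$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A ladder as in the theorem is regular by (\ref{gmi}), so its value lies in $L_r$ by Prop. \ref{cocycle} a).

For the converse put $h=1$ if $w_r>1$ and $h=0$ otherwise. Let $\cg$ be the $\bz_p$-span of the $g_{m,i}$ with $m\in I_r$ and, if $h=1$, of the series $\sum_ic_ig_{eN,i}$ where $\xi=\sum_ic_i\omega_i$. Looking at lowest terms, we see that $\cg$ is free of rank $ref+h$, that its elements are reduced, and that $m(g)>eN$ implies $g\in p\cg$. Let $\cm$ be the submodule of those $g$ for which $P=\ell_r(g)$ satisfies $E^{r-1}\mid\partial P$ and $v(\partial P)\geq N_{r-1}$. The first condition amounts to $(r-1)ef$ linear equations over $\bq_p$, and the second holds after multiplication by a power of $p$. So $\cm$ has rank at least $ef+h$.

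By Prop. \ref{primitive} the map $g\mapsto\kappa_P$ induces an injection
\[ \cm/p\cm\to H^1(K,\bz_p(r))/p.\]
Since $H^1(K,\bz_p(r))\cong\bz_p^{ef}\oplus\bz/w_r$, the target has dimension $ef+h$. So the injection is bijective, and $\cm\to H^1(K,\bz_p(r))$ is surjective by Nakayama's Lemma.
\end{proof}

\subsection{A basis}\label{sec:basis}
In this subsection and in section \ref{sec:vol} we assume that $p$ is odd and that $\varpi$ is not a norm from $K^c$. If $j\neq0$ and $w_{|j|}>1$, the torsion subgroup of $H^1(K,\bz_p(j))$ is generated by the cocycle $\delta_j=(\chi^j-1)/w_{|j|}$. Its reduction is a nonzero homomorphism $G_K\to\bof_p$ which factors through $\chi$, and so cuts out $K^c$.

\begin{lemma}\label{good}
Let $g$ be admissible and $P=\ell_r(g)$, and assume $E^{r-1}\mid\partial P$.
\begin{itemize}
\item[a)] One has $v(\partial P)\geq N_{r-1}$, so that $P$ is regular.
\item[b)] Assume that the coefficient of $u^{eN}$ in $g$ is divisible by $p$, and that $\kappa_P$ is the sum of a torsion class and a multiple of $p$. Then $m(g)>eN$.
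\end{itemize}
\end{lemma}

\begin{proof}
a) Suppose not. By Lemma \ref{dominant} b) we have $r\geq2$, and after multiplying $g$ by a positive power of $p$ we may assume that $v(\partial P)=N_{r-1}$ and $\bar g=0$. Then $P$ is regular and $\bar y_g=0$ by Lemma \ref{ybar} c), so we can choose $X\in pA$. Both $t^r$ and $t\,\partial P$ have valuation $N$, so Prop. \ref{cocycle} c) shows that $\bar\kappa=a\bar\alpha$ with $a\in\bof_p^\times$. Comparing the cocycle relations of $\kappa$ and $\alpha$ we find $\chi^{r-1}\equiv1\bmod p$, that is, $w_{r-1}>1$. The cup product $\kappa\cup\delta_{1-r}$ is a torsion element of $H^2(K,\bz_p(1))=\bz_p$, hence zero. So $\bar\alpha\cup\bar\delta_{1-r}=0$, which means that $\varpi$ is a norm from $K^c$ \cite[Ch. XIV, \S1]{serre}. This is a contradiction.

b) By Lemma \ref{ybar} c) all exponents of $\bar y_g$ are prime to $p$, and $\bar y_g=0$ only if $m(g)>eN$. If $\kappa_P$ is a multiple of $p$, we can arrange that $\bar X\in k[[u]]$. As we saw before (\ref{notimage}), $\bar y_g=\bar\Phi\bar X$ cannot have an order which is prime to $p$ and at most $eN$. So $\bar y_g=0$ and we are done.

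Otherwise $w_r>1$ and $\bar\kappa$ is a nonzero multiple of $\bar\delta_r$. We show that this is impossible. We have $\bar\ft=au^{e\rho}$ with $a\in k^\times$, and $Y=\bar X/\bar\ft$ satisfies
\[ Y^p-Y=y^*:=-a^{-p}u^{-eN}\bar y_g .\]
The Laurent polynomial $y^*$ has no constant term, so $\Tr_{k/\bof_p}\Res(y^*du/u)=0$. By Schmid's formula \cite[Ch. XIV, \S5]{serre} this means that $u$ is a norm from $k((u))(Y)$. Since $p$ is odd, $\varpi$ is a norm from each $K(\varpi^{1/p^n})$, and so $K^c\not\subseteq K_\infty$. By Prop. \ref{cocycle} b) the field $k((u))(Y)$ is the field of norms $\varprojlim_nK^c(\varpi^{1/p^n})$ of $K^cK_\infty$. Its norm map to $k((u))$ is computed componentwise, and $u=(\varpi^{1/p^n})_n$. The component $n=0$ shows that $\varpi$ is a norm from $K^c$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{basis}]
Let $\cg$ now be the span of the $g_{m,i}$ with $m\in I_r$, and let $\cm$ be the saturated submodule defined by $E^{r-1}\mid\partial\ell_r(g)$. It has rank at least $ef$. By Lemma \ref{good} the map $g\mapsto\ell_r(g)(\varpi)$ sends $\cm$ to $L_r$ and induces an injection $\cm/p\cm\to L_r/pL_r$. Since $L_r$ has rank $ef$, the map $\cm\to L_r$ is an isomorphism.

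Every $g\in\cm$ has $v(g)\geq N_{r-1}$, so its coordinates with $m\in I_{r-1}$ are divisible by $p$. The projection of $\cm$ to the remaining $ef$ coordinates is therefore injective modulo $p$, and hence bijective.
\end{proof}

The proof applies without change to $\cg_r=\bigoplus_{m\in I_r}\co_Fu^m$ in place of $\cg$, and shows that $\cg_r=\cm\oplus\cg_{r-1}$. Note that $\partial$ is an automorphism of each $\cg_j$. It follows that $\ell_j:\cg_j\to R_j$ is injective for all $j\geq1$ (take $r=j+1$), so that its image $\cp_j$ is a lattice in $R_j$. It also follows that for $r\geq2$ there is an exact sequence
\begin{equation}\label{seq}0\to L_r\to\cp_r\xrightarrow{\partial}\cp_{r-1}\to0.\end{equation}

\section{Relative volumes}\label{sec:vol}

For lattices $L,L'$ in the same $\bq_p$-vector space we write $[L:L']\in p^\bz$ for the generalized index.

\subsection{The index of $L_r$}
Let $S_r\subset R_r$ be the image of $u\co_F[u]$, and put
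\[ D_r=\bigoplus_{n\in J_r}n^{-r}\co_Fu^n\subset R_r.\]
Using the bijection $J_r\to I_r$, define a $\bq_p$-linear automorphism $\Theta$ of $R_r$ by
\[ \Theta\bigl(p^{-ri}\varphi^i(au^m)\bigr)=\ell_r(au^m)\qquad(a\in F,\ m\in I_r,\ p^im\in J_r).\]
Then $\Theta(D_r)=\cp_r$.

\begin{lemma}\label{Pvol}
For $r\geq1$ one has $[S_r:D_r]=1$ and $[D_r:\cp_r]=w_r$. If $w_r=1$ then $\Theta$ is an isometry.
\end{lemma}

\begin{proof}
The image $D'$ of $u^{n_r}\co_F[u]$ in $R_r$ is $\bigoplus_{n\in J_r}\co_Fu^n$. Since $E(0)=p$ we have $[S_r:D']=q^{r(n_r-1)}$. The map
\begin{equation}\label{count}\{(n,i)\mid n\in J_r,\ 1\leq i\leq v_p(n)\}\to\{1,\dots,n_r-1\},\qquad(n,i)\mapsto n/p^i\end{equation}
is bijective, so $[D_r:D']$ has the same value.

By (\ref{step}), up to terms of larger valuation, $\Theta$ fixes $au^n$ for $n\in J_r\setminus\{eN\}$ and sends $au^{eN}$ to $au^{eN}+p^r\sigma^{-1}(a)u^{e\rho}$. In $R_r$ we have $p^ru^{e\rho}=u^{e\rho}(p^r-E^r)$, and the right hand side has exponents in $J_r$ and top term $-\epsilon^ru^{eN}$. By Lemma \ref{division} b) the map induced by $\Theta$ on the graded pieces for $v$ is thus block triangular. Its diagonal blocks are the identity, except for the block $a\mapsto a-\bar\epsilon^{\,r}\sigma^{-1}(a)$ belonging to $n=eN$, and this block has the same image as (\ref{AS}). If $w_r=1$, then $\Theta$ is therefore an isometry and we are done.

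Assume $w_r>1$. Then the graded map is bijective in degrees outside $N+\bz$, and in degree $N$ its cokernel has order $p$ and is generated by $\xi u^{eN}$. Put $\cb=\{z\in R_r\mid v(z)\geq N\}\subseteq D_r$. By Nakayama's Lemma $\cb/\Theta\cb$ is cyclic, generated by $\ell_r(\xi u^{eN})$. Its order is $p^i=[D_r:\cp_r]$, and $i\geq1$. Choose $z\in\cb$ with $\Theta z=-p^i\ell_r(\xi u^{eN})$. Then $z\notin p\cb$, so that $N\leq v(z)<N+1\leq v(\Theta z)$, and this forces $v(z)=N$. Let $g_z\in\cg_r$ correspond to $z\in D_r$ and put
\[ g_0=g_z+p^i\xi u^{eN}.\]
Then $E^r\mid\ell_r(g_0)$, and $v(\ell_r(g_0))=v(z)=N$ in $\ct$ by (\ref{step}).

Let $g$ be $g_0$ divided by the largest power of $p$ which divides it, and $P=\ell_r(g)$. Then $g$ is reduced with $m(g)\leq eN$, and $P$ is regular by Lemma \ref{good} a). Since $P(\varpi)=0$ we have $b=\beta t^r$ with $\beta\in\bq_p$, so $\kappa=\beta(\chi^r-1)$ and $\kappa_P$ is torsion. By Lemma \ref{good} b) the coefficient of $u^{eN}$ in $g$ is not divisible by $p$. Hence $g=p^{-i}g_0$ and $v(P)=N-i$, and (\ref{close}) gives $v_p(\beta)=-i$. Now $\kappa$ is integral by Prop. \ref{cocycle} and is not divisible by $p$ by Prop. \ref{primitive}. This says that $p^i=w_r$.
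\end{proof}

The next formula is the non-equivariant conjecture, for which see \cite{fkm}. We include the proof since the rest of the paper builds on it.

\begin{prop}\label{index}
Let $\mathfrak d=E'(\varpi)\co_K$ be the different of $K/\bq_p$. For $r\geq2$
\[ [\co_K:L_r]=q^r\cdot[\co_K:(r-1)!\,\mathfrak d^{r-1}]\cdot w_r/w_{r-1}.\]
\end{prop}

\begin{proof}
Consider the isomorphism $\Psi:R_r\to K\oplus R_{r-1}$ given by $Z\mapsto(Z(\varpi),\partial Z)$. Filter $S_r$ and $S_{r-1}$ by the powers of $E$, so that all graded pieces are copies of $\varpi\co_K$. For $1\leq i\leq r-1$ the map $\partial$ sends the $i$-th piece of $S_r$ to the $(i-1)$-th piece of $S_{r-1}$ by multiplication with $i\varpi E'(\varpi)$. Hence
\begin{equation}\label{PsiS}[\varpi\co_K\oplus S_{r-1}:\Psi S_r]=\prod_{i=1}^{r-1}[\varpi\co_K:i\varpi E'(\varpi)\cdot\varpi\co_K].\end{equation}
By (\ref{seq}) we have
\begin{equation}\label{PsiP}[\varpi\co_K:L_r]\cdot[S_{r-1}:\cp_{r-1}]=[\varpi\co_K\oplus S_{r-1}:\Psi S_r]\cdot[S_r:\cp_r],\end{equation}
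and it remains to insert Lemma \ref{Pvol}.
\end{proof}

\subsection{The case $p\nmid|G|$}
We now prove Corollary \ref{tnc}. Let $G=\Gal(K/\bq_p)$. As explained in \cite[\S3, \S4.3]{df}, one may enlarge $K$ and assume that $K=F(\sqrt[e]{-p})$ with $p-1\mid e$. The conjecture is a separate statement for each irreducible character of $G$. Put $\Delta'=\Gal(K/F(\mu_p))$. The characters which are trivial on $\Delta'$ belong to the abelian field $F(\mu_p)$, and for them the conjecture is known (\cite{kato}, \cite{bb}, \cite{venj}; see \cite[\S6]{df}).

For the other characters we use the last proposition of \cite[\S3]{df}. Choose $\bz_p[G]$-bases $\beta$ of $H^1(K,\bz_p(1-r))$ modulo torsion and $\beta'$ of $\mathfrak d^{-1}$, and write
\[(r-1)!\,p^{r-1}\exp^*(\beta)=a\beta',\qquad a\in\bq_p[G]^\times.\]
That proposition says that the conjecture holds at an irreducible representation which is nontrivial on $\Delta'$ if and only if the determinant of $a$ in this representation is a $p$-adic unit. The valuation of the determinant is the same for representations conjugate over $\bq_p$. Moreover, the lattices $\exp^*H^1(K,\bz_p(1-r))$ and $\mathfrak d^{-1}$ are dual to $L_r$ and $\co_K$ under the trace form. So we have to show that
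\begin{equation}\label{goal}[\be L_r:(r-1)!\,p^{r-1}\be\co_K]=1\end{equation}
for each primitive central idempotent $\be\in\bz_p[G]$ which annihilates $\Delta'$-invariants.

Choose $\varpi$ with $\varpi^e=-p(1+p)$. Its norm to $\bq_p$ is $\pm p^f(1+p)^f$. This does not lie in the norm group $p^\bz\mu_{p-1}(1+p^2\bz_p)$ of $\bq_p^c$, so $\varpi$ is not a norm from $K^c=K\bq_p^c$. Let $\gamma\in G$ act on $\ct$ by its usual action on $F$ and by $\gamma(u)=(\gamma\varpi/\varpi)u$. This action fixes $E$, preserves $v$, and commutes with $\varphi$, $\partial$ and evaluation at $\varpi$. All lattices and maps of the last subsection are therefore equivariant.

Let $j\geq1$. Since $\Delta'$ fixes $u^{eN_j}$, the exceptional block of $\Theta$ does not occur in $\be R_j$, and so $[\be D_j:\be\cp_j]=1$. The rank $d(n)$ of $\be\co_Fu^n$ satisfies $d(pn)=d(n)$ because $\varphi$ is equivariant. Counting (\ref{count}) with the weights $d(n)$ gives $[\be S_j:\be D_j]=1$. Finally $\varpi E'(\varpi)=-ep$ and $\be\varpi\co_K=\be\co_K$. So the $\be$-components of (\ref{PsiS}) and (\ref{PsiP}) give (\ref{goal}). \qed

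\section{The relative position}\label{sec:pos}

\subsection{Arbitrary ramification}
Here $\varpi$ is again any uniformizer. We use the description of the ramification filtration by discs around the conjugates $\varpi'$ of $\varpi$ over $F$ (\cite[Ch. IV, \S3]{serre}, \cite[Appendice]{deligne}), which is also the starting point of \cite{as}. For $s\geq1/e$ put
\[ \nu(s)=\sum_{\varpi'}\min\{s,v_p(\varpi-\varpi')\}-1.\]
This is the Herbrand function of $K/F$ at $es-1$, and $K^{(\nu(s))}$ is the fixed field of the group $\{\tau\in G_F\mid v_p(\tau\varpi-\varpi)>s\}$.

\begin{lemma}\label{hermite}
The image of $c\in K^{(\nu)}$ in $R_r$ has valuation at least $v_p(c)-r\nu$.
\end{lemma}

\begin{proof}
Write $\nu=\nu(s)$ and $T=E/p$. By Hermite's interpolation formula, $c$ is represented by the polynomial
\[ Q(u)=\sum_{\varpi'}c'\cdot\Res_{z=\varpi'}\frac{T(z)^r-T(u)^r}{z-u}\cdot\frac{dz}{T(z)^r},\]
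where $c'$ is the conjugate of $c$ corresponding to $\varpi'$. Group the $\varpi'$ into open discs $v_p(z-\varpi')>s$. On each disc $c'$ is constant. The sum of the residues of a rational function in such a disc has valuation at least $s$ plus the Gauss valuation of the function at the boundary. For $T(z)$ this Gauss valuation is $\nu$. Since $v(T)=0$, the polynomial $(T(z)^r-T(u)^r)/(z-u)$ has valuation $\geq-1/e$ for $v_p(z),v_p(u)\geq1/e$. So $v(Q)\geq v_p(c)+s-1/e-r\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{position}]
By Lemmas \ref{hermite} and \ref{division} b), each $c\in M_r$ is represented in $R_r$ by a polynomial $P$ with exponents in $J_r$ and $v(P)>N-1$. By (\ref{step}) also $g=(1-p^{-r}\varphi)P$ has valuation $>N-1\geq N_{r-1}$. So $P$ is regular, and $c\in L_r$ by Prop. \ref{cocycle} a).

Let $d_K$ be the exponent of the different, $e_i=[K^{(\nu_i)}:F]$, $e_{-1}=0$ and $e(\nu)=[K^{(\nu)}:F]$. The derivative of $\nu(s)$ is the number $e/e(\nu)$ of conjugates with $v_p(\varpi-\varpi')>s$. Hence
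\begin{align*}\sum_i(e_i-e_{i-1})\nu_i&=\int_0^\infty(e-e(\nu))\,d\nu=e\int_{1/e}^\infty\Bigl(\frac e{e(\nu(s))}-1\Bigr)ds\\&=e\sum_{\varpi'\neq\varpi}\Bigl(v_p(\varpi-\varpi')-\frac1e\Bigr)=d_K-e+1.\end{align*}
Fix an $F$-complement of $K^{(\nu_{i-1})}$ in $K^{(\nu_i)}$ and an $\co_F$-lattice $V_i$ in it (with $V_0$ a lattice in $K^{(0)}$). Then $M_r$ is commensurable with $\bigoplus_ip^{\lfloor r(\nu_i+N_1)\rfloor}V_i$, with bounds independent of $r$. So
\[ \log_q[\co_K:M_r]=r(d_K+1)+e\rho_r+O(1).\]
Let $p$ be odd and let $s_p$ denote the sum of the $p$-adic digits. Prop. \ref{index} and the formula $v_p(n!)=(n-s_p(n))/(p-1)$ give
\[ \log_p[L_r:M_r]=ef\cdot\frac{s_p(r-1)}{p-1}+v_p(w_{r-1})-v_p(w_r)+O(1).\]
Now $v_p(w_j)\leq v_p(j)+O(1)$, and $s_p(r-1)/(p-1)+v_p(r-1)$ is at most the number of digits of $r-1$. So the right hand side is at most $ef\log_pr+O(1)$, and equality holds along $r=p^n-1$. The elementary divisors of $M_r$ have valuations $r(\nu_i+N_1)+O(1)$ with multiplicities $f(e_i-e_{i-1})$, and the last assertion follows.
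\end{proof}

\subsection{A closed formula for small $e$}

\begin{prop}\label{closed}
Let $p$ be odd and $r\geq2$, and assume that
\[ |(p-1)n-er|>e\,(v_p(n)+1)\qquad\text{for all }n\geq1.\]
Then $e<p-1$, and for any uniformizer $\varpi$ with $\varpi^e\in F$ one has
\[ L_r=\bigoplus_{m=n_r}^{n_r+e-1}\frac{(r-1)!\,p^{r-1}}{m(m+e)\cdots(m+(r-1)e)}\cdot\co_F\,\varpi^m.\]
\end{prop}

\begin{proof}
The hypothesis implies that $e<p-1$, and that neither $e\rho_r$ nor $e\rho_{r-1}$ is an integer. So $w_r=w_{r-1}=1$. A unit of $F$ with norm $1+p$ to $\bq_p$ is not a norm from $K^c$. Multiplying $\varpi$ by it if necessary, we may assume that we are in the situation of section \ref{sec:basis}.

For $a\in\co_F$ and $m$ in the given range put
\[ P=a\int_0^uz^{m-1}E(z)^{r-1}dz.\]
Its exponents $n$ lie in $J_r$, the coefficient of $u^n$ lies in $n^{-1}\co_F$, and the corresponding term has valuation $>N-1-v_p(n)$. In particular $P\in D_r$. Apply the hypothesis to $n$ and, if $p\mid n$, to $n/p$. Together with (\ref{step}) it shows that $\Theta$ changes each term of $P$ by an element of valuation $>N-1$. The elements of valuation $>N-1$ lie in $D_r$, and they lie in $\cp_r$ because $\Theta$ is an isometry. So $P\in\cp_r$, and $P(\varpi)\in L_r$ by (\ref{seq}).

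Since $E=p(1-(u/\varpi)^e)$, Euler's Beta integral gives
\[ P(\varpi)=\frac{a\,(r-1)!\,(ep)^{r-1}\varpi^m}{m(m+e)\cdots(m+(r-1)e)}.\]
This proves that the right hand side of the proposition is contained in $L_r$. The product of its $e$ denominators is $\prod_{n\in J_r}n$, which has valuation $n_r-1$ by (\ref{count}). So its index in $\co_K$ is $q\cdot[\co_K:(r-1)!\,p^{r-1}\co_K]$, and this equals $[\co_K:L_r]$ by Prop. \ref{index}.
\end{proof}

\begin{remark}
For $p=11$, $K=\bq_p(\varpi)$ with $\varpi^3=p$, and $r=5$, Prop. \ref{closed} gives
\[ L_5=p^5\bz_p\oplus p^5\bz_p\varpi\oplus p^3\bz_p\varpi^2.\]
So $L_r$ need not be a fractional ideal even when the ramification is small compared with $p$.
\end{remark}

\end{document}
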